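\documentclass[a4paper,11pt,leqno]{amsart}

\usepackage{amssymb,amsmath,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Orbits of holomorphic rigid geometric structures]{Orbits of holomorphic rigid geometric structures on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
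We study the local symmetries of holomorphic rigid geometric structures on compact complex manifolds, K\"ahler or not. For a unimodular structure, we prove that all the orbits of the Killing algebra are compact and have the same dimension. In particular, local homogeneity on a nonempty open set implies local homogeneity everywhere. In Kodaira dimension zero, the open dense set given by Gromov's theorem is always the whole manifold.

If a compact complex manifold of nonnegative Kodaira dimension carries a holomorphic rigid geometric structure, we prove that its algebraic reduction is a holomorphic Seifert fibration with locally homogeneous fibers.
\end{abstract}

\maketitle

\section{Introduction}

Complex tori, with their flat affine connection, are the most familiar compact manifolds carrying a holomorphic rigid geometric structure. A torus may have very few meromorphic functions, but they are always organized in the same way: all of them are invariant under one subtorus, and the quotient by this subtorus is an abelian variety with the same function field. Compact homogeneous complex manifolds behave similarly~\cite{GR}. For an arbitrary compact complex manifold, the algebraic reduction (the map defined by all the meromorphic functions) is only meromorphic, and its fibers may be singular or jump in dimension.

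We show that the picture seen on tori survives whenever the manifold carries a rigid structure in Gromov's sense and a pluricanonical form. The definitions are recalled in section~\ref{s2}.

\begin{theorem}\label{reduction}
Let $M$ be a compact connected complex manifold of nonnegative Kodaira dimension, endowed with a holomorphic rigid geometric structure $\phi$. Then the algebraic reduction of $M$ is a holomorphic Seifert fibration. Its fibers have torsion canonical bundle and are the orbits of a locally constant sheaf of Killing fields of $\phi$.
\end{theorem}

Dumitrescu proved in~\cite{Du1,Du4} that, away from a nowhere dense analytic subset, the fibers of the algebraic reduction lie in orbits of local isometries. Theorem~\ref{reduction} shows that nothing degenerates along this subset. It applies, for instance, to every compact manifold whose cotangent bundle is generated by holomorphic $1$-forms, closed or not (compare with the description of subvarieties of tori in~\cite{Ue}).

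The next two results concern the full Killing algebra.

\begin{theorem}\label{main}
Let $\phi$ be a unimodular holomorphic rigid geometric structure on a compact connected complex manifold $M$. Then all the orbits of the Killing algebra of $\phi$ are compact, have the same dimension, and are the fibers of a holomorphic Seifert fibration.

In particular, if $\phi$ is locally homogeneous on a nonempty open set, then it is locally homogeneous on $M$.
\end{theorem}

\begin{theorem}\label{gromov}
Let $M$ be a compact connected complex manifold of Kodaira dimension zero, for instance with trivial canonical bundle. If the automorphism group of a holomorphic rigid geometric structure $\phi$ on $M$ has a dense orbit, then $\phi$ is locally homogeneous on $M$.
\end{theorem}

Theorem~\ref{main} is our main result. Its background is Gromov's theorem~\cite{Gro,DG}, by which a rigid structure with a dense orbit of local isometries is locally homogeneous on an open dense set. Whether this set can be smaller than the manifold is a long-standing question (see~\cite[7.3.C]{DG} and~\cite[Question 1.2]{Fr}). For real structures on compact manifolds, it is known to be the whole manifold for contact Anosov flows with smooth splitting~\cite{BFL}, for three dimensional Lorentz metrics which are analytic~\cite{Du3} or have a dense isometry orbit~\cite{Fr}, and for complete aspherical analytic Lorentz manifolds with semisimple Killing algebra~\cite{Me}. Dumitrescu~\cite{Du5} proved the same for analytic unimodular affine connections on compact surfaces, and asked what happens in higher dimension. Unimodularity cannot be dropped from his result~\cite{DGu}.

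In the holomorphic category, local homogeneity everywhere was known for structures of affine type on K\"ahler Calabi--Yau manifolds~\cite{Du1} and on threefolds with a holomorphic Riemannian metric~\cite{Du2}. Its extension from an open set was known for unimodular structures when the Killing algebra is unimodular and simply transitive~\cite[Corollary 2.2]{Du4}. On a simply connected manifold with trivial canonical bundle, an open orbit is impossible~\cite{Du4,BCDG}.

Theorems~\ref{main} and~\ref{gromov} settle the holomorphic form of the question in every dimension and for every rigid structure. Theorem~\ref{main} goes further, since it assumes no open orbit: Gromov's stratification by orbits has a single stratum. Our proof uses the complex structure in an essential way, and it does not settle Gromov's question for real structures.

The method is to show that the volume of a generic orbit is a Hermitian form in the values of its volume form on the Killing fields, at any one point, with coefficients that do not depend on the orbit. Hence the Killing fields cannot degenerate. The idea of playing a nonzero volume against a singular orbit comes from the work of Goldman and Hirsch on affine manifolds with parallel volume~\cite{GH}. Related cohomological obstructions appear in~\cite{BL}.

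Section~\ref{s2} collects the facts we need about rigid structures and states theorem~\ref{general}, from which the three results above follow. Section~\ref{s3} contains the volume estimate, and section~\ref{s4} deduces theorem~\ref{general} from it. In section~\ref{s5} we prove theorems~\ref{reduction}, \ref{main} and~\ref{gromov} and discuss their hypotheses.

\section{Holomorphic rigid geometric structures}\label{s2}

Throughout, $M$ is a connected complex manifold of dimension $n$, with canonical bundle $K_M$. When $M$ is compact, $a(M)$ is the transcendence degree of its field of meromorphic functions. The Kodaira dimension is nonnegative if some $K_M^m$, $m\ge1$, has a nonzero holomorphic section. It is zero if, in addition, no $K_M^m$ has two independent sections.

Let $R^r(M)$ be the bundle of holomorphic $r$-frames. Its structure group $D^r$ is the connected linear algebraic group of $r$-jets of local biholomorphisms of $(\CC^n,0)$.

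\begin{definition}
A \emph{holomorphic geometric structure} of order $r$ is a $D^r$-equivariant holomorphic map $\phi$ from $R^r(M)$ to a smooth quasi-projective variety on which $D^r$ acts algebraically.

A \emph{meromorphic geometric structure} is a holomorphic one, defined outside a proper analytic subset, whose expression in every chart of $M$ is meromorphic. The points across which it does not extend as a holomorphic structure form an analytic subset, its \emph{polar set}.
\end{definition}

For $s\ge r$, the $(s-r)$-jet of $\phi$ is a structure of order $s$, which we denote by $\phi^s$. Let $N^s$ be the kernel of $D^s\to D^{s-1}$.

\begin{definition}
A holomorphic geometric structure $\phi$ is \emph{rigid} if, for some $s$, the group $N^s$ acts freely on the image of $\phi^s$.
\end{definition}

This is Gromov's definition, and the condition then holds for all larger $s$~\cite{Gro,DG}. Holomorphic Riemannian metrics, affine and projective connections, and conformal structures in dimension at least three are rigid. So is a family of $1$-forms generating the cotangent bundle. Adding another holomorphic structure to a rigid one gives a rigid structure.

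A \emph{Killing field} of $\phi$ is a local holomorphic vector field whose flow preserves $\phi$. The structure is \emph{locally homogeneous} on an open set if its Killing fields span the tangent space at every point of this set. We use the following theorem of Gromov~\cite[\S\S1.6--1.7]{Gro}, whose first part goes back to Amores~\cite{Am} (see also~\cite{DG,Be,CQ}, and~\cite{Du1} for the holomorphic setting).

\begin{theorem}\label{facts}
Let $\phi$ be a holomorphic rigid geometric structure on $M$.

(i) The Killing fields form a locally constant sheaf. Its stalk is a finite dimensional Lie algebra, the Killing algebra of $\phi$.

(ii) For all large $s$, the lifts to $R^s(M)$ of a local basis of Killing fields are linearly independent at every point, and they span the kernel of $d\phi^s$ on a dense open set.
\end{theorem}

Let $\phi$ be holomorphic and rigid, and let $\psi$ be a meromorphic geometric structure. Denote by $\cG$ the sheaf of Killing fields of $\phi$ which preserve $\psi$ outside its polar set. By the identity principle, $\cG$ is locally constant on all of $M$, and its flows preserve the polar set. The \emph{orbit} of $x\in M$ is the set of points reached from $x$ by finitely many of these flows. It is an immersed complex submanifold whose tangent space at $x$ is the image of the evaluation map $\ev_x:\cG_x\to T_xM$.

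The following is the meromorphic version of Gromov's theorem~\cite[Theorem 2.1]{Du4}. It is needed only in section~\ref{s5}.

\begin{theorem}\label{opendense}
Assume $M$ compact, and let $k$ be the largest dimension of an orbit of $\cG$. Then $k\ge n-a(M)$. If the automorphism group of $(\phi,\psi)$ has a dense orbit, then $k=n$.
\end{theorem}

\begin{definition}
The sheaf $\cG$ \emph{preserves a section $\Omega$ of $K_M^m$ up to constants} if, for every germ $\xi$ in $\cG$, the Lie derivative $L_\xi\Omega$ is a constant multiple of $\Omega$. A structure is \emph{unimodular} if its Killing fields preserve, up to constants, a nowhere vanishing holomorphic section of some $K_M^m$, $m\geq 1$.
\end{definition}

Holomorphic Riemannian metrics are unimodular, and so are holomorphic affine connections with a parallel volume form. Any structure becomes unimodular when a holomorphic volume form is added to it.

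By a \emph{holomorphic Seifert fibration} we mean a nonsingular holomorphic foliation whose leaves are compact and have finite holonomy. By Reeb stability, each leaf has a saturated neighborhood which is the quotient, by a free action of a finite group, of a smooth proper family over a ball. The leaf space is then a complex orbifold and the quotient map is holomorphic.

We can now state the general result.

\begin{theorem}\label{general}
Let $M$ be a compact connected complex manifold, $\phi$ a holomorphic rigid geometric structure and $\psi$ a meromorphic geometric structure on $M$. Assume that the sheaf $\cG$ of Killing fields of $(\phi,\psi)$ preserves, up to constants, a nonzero holomorphic section $\Omega$ of $K_M^m$, for some $m\ge1$. Then the orbits of $\cG$ are the fibers of a holomorphic Seifert fibration.
\end{theorem}

Note that $\Omega$ is allowed to have zeros.

\section{Volume of the generic orbits}\label{s3}

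In this section and the next we work under the hypotheses of theorem~\ref{general}. Let $k$ be the largest dimension of an orbit, and let $k+d$ be the dimension of the stalks of $\cG$. We assume $k\ge1$, since otherwise there is nothing to prove.

Fix Hermitian metrics on $TM$ and on the flat vector bundle with fibers $\cG_x$. The continuous function
$$J(x)=\|\Lambda^k\ev_x\|$$
vanishes exactly where the orbit has dimension less than $k$. If $\cO$ is a $k$-dimensional orbit, $x\in\cO$ and $e\in\Lambda^kT_x^*\cO$, then $\ev_x^*e\in\Lambda^k\cG_x^*$ satisfies
\begin{equation}\label{norm}
|\ev_x^*e|=J(x)\,|e|.
\end{equation}
Let $dA$ be the volume measure on $\cO$, normalized by $i^{k^2}e\wedge\bar e=|e|^2\,dA$.

\begin{theorem}\label{bound}
There exist a constant $C$ and a dense subset of $M$ such that the orbit $\cO$ of any point of this subset has dimension $k$ and satisfies
$$\int_{\cO}J^{-2}\,dA\le C.$$
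\end{theorem}

The proof has four steps.

\medskip
\noindent{\bf Step 1: Compactification of the frame bundle.}
Remove from $M$ the polar set of $\psi$ and the zero sets of $\Omega$ and $J$. What remains is the complement $M_1$ of a proper analytic subset, and it is a union of orbits.

Let $M'\to M_1$ be a connected component of the finite unramified covering formed by the $m$-th roots of $\Omega$. It carries a holomorphic volume form $\omega$ with $\omega^m=\Omega$. The Killing fields lift to $M'$ and satisfy
$$L_\xi\omega=c(\xi)\,\omega,$$
where the constant $c(\xi)$ does not change under analytic continuation of $\xi$.

The structure $(\phi,\psi)$ is holomorphic and rigid on $M_1$. Choose $s$ so large that theorem~\ref{facts}(ii) holds for it and that $N^s$ acts freely on the image of $(\phi,\psi)^s$. Put $R=R^s(M')$. Let $\pi:R\to M$ be the projection, and let $\Phi:R\to Z\subset\PP^N$ be the map given by $(\phi,\psi)^s$. We use the same letters for $\omega$ and its pull-back to $R$, and for a Killing field and its lift.

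\begin{lemma}\label{compactify}
The manifold $R$ is the complement of a simple normal crossing divisor $D$ in a compact connected complex manifold $\widehat R$ with the following properties.

(i) The maps $\pi:R\to M$ and $\Phi:R\to\PP^N$, and the form $\omega$, extend holomorphically to $\widehat R$.

(ii) There is a smooth closed real $(1,1)$-form $\kappa$ on $\widehat R$ which is positive on each fiber of $R\to M'$. Every nonempty irreducible algebraic subvariety $V$ of such a fiber satisfies $\int_V\kappa^{\dim V}\ge1$.
\end{lemma}

\begin{proof}
Choose a faithful algebraic representation $W$ of $D^s$, and let $E\to M$ be the vector bundle associated with $R^s(M)$ and $W$. A frame at $x$ defines an isomorphism $W\to E_x$. This embeds $R^s(M)$ in the projective bundle $\PP(\operatorname{Hom}(W,E)\oplus\CC)$. Over a chart $U$, its closure is $U\times\overline{D^s}$, where $\overline{D^s}$ is a projective variety. Hence this closure is a compact analytic space. Take its fiber product over $M$ with the compact space $\{t\in K_M: t^m=\Omega\}$, and let $\overline R$ be the irreducible component containing $R$. The complement of $R$ in $\overline R$ is analytic.

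Over a chart we have $\Phi(x,g)=g^{-1}\cdot\Phi(x,1)$. Since $\Phi(\cdot,1)$ is meromorphic and the action is algebraic, $\Phi$ is meromorphic on $\overline R$. Let $\widehat R$ be a resolution of the closure of its graph, which is an isomorphism over $R$ and makes the boundary a simple normal crossing divisor~\cite{BM}. The form $\omega$ is bounded near $D$, because $\omega^{\otimes m}=\pi^*\Omega$ is holomorphic on $\widehat R$. So $\omega$ extends.

For $\kappa$, pull back the Chern form of the hyperplane bundle of the projective bundle, for the metric induced by a Hermitian metric on $\operatorname{Hom}(W,E)\oplus\CC$. On each fiber it is a Fubini--Study form, so the integral in (ii) is the degree of the closure of $V$.
\end{proof}

By the theorems of Remmert and Sard, the projective variety $\Phi(\widehat R)$ has a smooth dense Zariski open subset $Y$ over which $\Phi$, and its restriction to every intersection of components of $D$, are submersions. Over $Y$, the pair $(\widehat R,D)$ is therefore a locally trivial $C^\infty$ fibration.

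Put $R^\circ=R\cap\Phi^{-1}(Y)$. This is the complement of a proper analytic subset of $R$. For $p\in R^\circ$, let $\overline P_p$ be the connected component of the fiber of $\Phi$ in $\widehat R$ through $p$, and let $P_p=\overline P_p\setminus D$. Thus $\overline P_p$ is a compact complex manifold, $D\cap\overline P_p$ is a simple normal crossing divisor in it, and $P_p$ is connected.

By theorem~\ref{facts}(ii), $P_p$ has dimension $k+d$ and the Killing fields span its tangent spaces. So $P_p$ is an orbit of the lifted Killing fields, and $\pi$ maps it submersively onto the orbit of $\pi(p)$.

\medskip
\noindent{\bf Step 2: Volume forms on the orbits.}
Near a point of $M'$, the orbits are locally the level sets of a submersion $w=(w_1,\dots,w_{n-k})$. On each level set, let $\omega/dw$ be the $k$-form defined by
$$dw_1\wedge\dots\wedge dw_{n-k}\wedge(\omega/dw)=\omega .$$
Another choice of $w$ multiplies it by a constant on each level set. It is closed, being holomorphic of top degree. Since Killing fields preserve $w$, it satisfies $L_\xi(\omega/dw)=c(\xi)\,\omega/dw$.

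\begin{lemma}\label{residue}
Let $p\in R^\circ$, let $\cO$ be the orbit of $x=\pi(p)$, and let $e\in\Lambda^kT^*_x\cO$. There is a unique holomorphic $k$-form $\nu_{p,e}$ on $\overline P_p$ which equals $\pi^*e$ at $p$ and which, on $P_p$, is locally a constant multiple of the pull-back of $\omega/dw$. This form is closed, and on $P_p$ it satisfies
\begin{equation}\label{semi}
L_\xi\nu_{p,e}=c(\xi)\,\nu_{p,e}\qquad\text{for every Killing field }\xi .
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness follows from the connectedness of $P_p$. Closedness and~\eqref{semi} follow from the same properties of $\omega/dw$.

For existence, take $v_1,\dots,v_{n-k}\in T_{\Phi(p)}Y$. Near any point of $\overline P_p$, lift them to holomorphic sections of $T\widehat R$ along $\overline P_p$, contract $\omega$ with these lifts, and restrict the result to $\overline P_p$.

Near a point of $P_p$, the functions $w_i$ are constant on the local fibers of $\Phi$, so $w_i=g_i\circ\Phi$ for some holomorphic functions $g_i$ on an open subset of $Y$. The form just constructed is then $\det(dg_i(v_j))$ times the pull-back of $\omega/dw$. In particular it does not depend on the lifts. The local forms therefore agree on the dense set $P_p$, and they glue to a holomorphic form on $\overline P_p$.

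This form is nonzero at $p$ if the $v_j$ are the images of vectors at $p$ whose projections to $M$ span a complement of $T_x\cO$. A suitable multiple of it is $\nu_{p,e}$.
\end{proof}

\medskip
\noindent{\bf Step 3: The periods.}
Let $U\subset M$ be a coordinate ball, and let $\fg$ be the space of sections of $\cG$ over $U$. Fix $p_0\in R^\circ$ over a point of $U$, and write $P_0=P_{p_0}$.

Let $\cW\subset\widehat R$ be the connected component containing $p_0$ of the preimage of a small ball in $Y$ around $\Phi(p_0)$. For $p\in\cW\setminus D$, the inclusions $\overline P_p\subset\cW$ and $P_p\subset\cW\setminus D$ are homotopy equivalences. We regard the class $[\nu_{p,e}]$ as an element of $H^k(\cW,\CC)$. Let
$$\rho:H^k(\cW,\CC)\to H^k(\cW\setminus D,\CC)$$
be the restriction map. The following proposition is the place where rigidity enters.

\begin{proposition}\label{periods}
There is a linear map $\ell:\Lambda^k\fg^*\to H^k(\cW\setminus D,\CC)$ such that, for all $p$ close to $p_0$ and all $e$,
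$$\rho[\nu_{p,e}]=\ell(\ev_x^*e),\qquad x=\pi(p).$$
\end{proposition}

\begin{proof}
We first construct a parallelism near $P_0$ which commutes with $\cG$. The canonical form $\theta$ of $R=R^s(M')$ is a vector valued $1$-form, invariant under all local biholomorphisms of $M'$. It is surjective at each point, and its kernel is the tangent space to the $N^s$-orbit.

Since $N^s$ acts freely at $\Phi(p_0)$, there are holomorphic functions $f_1,\dots,f_l$, with $l=\dim N^s$, on a neighborhood $Z_0$ of $\Phi(p_0)$ in $Z$, whose differentials are independent on the tangent spaces of the $N^s$-orbits. By equivariance of $\Phi$, the forms $\theta$ and $d(f_j\circ\Phi)$ make up a coframe on the open set $R\cap\Phi^{-1}(Z_0)$, which contains $P_0$. This coframe is invariant under $\cG$. So the vector fields which are constant in this coframe commute with all Killing fields.

Choose smooth cycles $\gamma_1,\dots,\gamma_b$ in $P_0$ which form a basis of $H_k(P_0,\CC)$. Choose a connected, relatively compact open subset $K\subset P_0$ containing these cycles and $p_0$. Let $\mathcal E$ be the vector space of holomorphic $k$-forms $\beta$ on $K$ such that $L_\xi\beta=c(\xi)\beta$ for every local Killing field $\xi$.

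The zero set of such a form is open and closed in $K$, because the Killing fields are transitive on $P_0$. Hence evaluation at $p_0$ embeds $\mathcal E$ in $\Lambda^kT^*_{p_0}P_0=\Lambda^k\fg^*$. Extend the linear forms $\beta\mapsto\int_{\gamma_j}\beta$ from $\mathcal E$ to linear forms $\ell_j$ on $\Lambda^k\fg^*$.

Every $p$ close to $p_0$ is of the form $T^1(p_0)$, where $T^t$ is the flow of a small constant vector field. If this field is small enough, then for $0\le t\le1$ the map $T^t$ is defined on $K$, it sends $K$ into $\cW\setminus D$, and $T^t(p_0)$ stays over $U$. The differential of $T^t$ sends each Killing field to its analytic continuation along the trajectory. It follows that $T^1$ maps the connected set $K$ into $P_p$.

It also follows, using~\eqref{semi}, that $\beta=(T^1)^*\nu_{p,e}$ belongs to $\mathcal E$. For $\xi_1,\dots,\xi_k\in\fg$ we have
$$\beta(\xi_1,\dots,\xi_k)(p_0)=\nu_{p,e}(\xi_1,\dots,\xi_k)(p)=e(\xi_1(x),\dots,\xi_k(x)),$$
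so the value of $\beta$ at $p_0$ is $\ev_x^*e$. Finally, the cycle $T^1(\gamma_j)$ of $P_p$ is homologous to $\gamma_j$ in $\cW\setminus D$. Therefore
$$\langle\rho[\nu_{p,e}],\gamma_j\rangle=\int_{T^1(\gamma_j)}\nu_{p,e}=\int_{\gamma_j}\beta=\ell_j(\ev_x^*e).$$
The forms $\ell_j$ are the components of the required map $\ell$.
\end{proof}

\medskip
\noindent{\bf Step 4: The volume as a Hermitian form.}
For $p\in R^\circ$ and $e$ as above, put
$$I(p,e)=i^{k^2}\int_{\overline P_p}\nu_{p,e}\wedge\overline{\nu_{p,e}}\wedge\kappa^d .$$
This number is finite because $\overline P_p$ is compact. Proposition~\ref{periods} only controls the periods on the open part $P_p$. The next lemma, a classical observation, shows that the boundary does not contribute.

\begin{lemma}\label{type}
Let $X$ be a compact complex manifold of dimension $k+d$, and let $D_X\subset X$ be a simple normal crossing divisor. If $\alpha\in H^k(X,\CC)$ vanishes on $X\setminus D_X$, then $\int_X\alpha\wedge\eta=0$ for every smooth closed form $\eta$ of type $(d,k+d)$.
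\end{lemma}

\begin{proof}
The class $\alpha$ comes from $H^k(X,X\setminus D_X)\simeq H_{k+2d}(D_X)$. So the integral equals, up to sign, the integral of $\eta$ over a cycle in $D_X$. We may take this cycle to be a combination of smooth simplices, each contained in one component of $D_X$. These components have complex dimension $k+d-1$, so $\eta$ restricts to zero on them.
\end{proof}

\begin{proposition}\label{hermitian}
There is a constant $C$ such that, for all $p\in R^\circ$ and all $e$,
$$I(p,e)\le C\,J(\pi(p))^2\,|e|^2 .$$
\end{proposition}

\begin{proof}
We keep the notation of Step 3 and work first near $p_0$. The formula
$$h(\alpha,\beta)=i^{k^2}\int_{\overline P_p}\alpha\wedge\bar\beta\wedge\kappa^d$$
defines a Hermitian form on $H^k(\cW,\CC)$. It does not depend on $p$, since $\kappa$ is closed and the fibers $\overline P_p$ are homologous in $\cW$.

Let $\mathcal V$ be the span of the classes $[\nu_{p,e}]$ for $p$ close to $p_0$. Apply lemma~\ref{type} on $\overline P_p$ to $\eta=\overline{\nu_{p,e}}\wedge\kappa^d$. It shows that $\ker\rho$ is $h$-orthogonal to every $[\nu_{p,e}]$, hence to $\mathcal V$. So the restriction of $h$ to $\mathcal V$ descends to $\rho(\mathcal V)$. Extend it to a Hermitian form on $H^k(\cW\setminus D,\CC)$ and pull it back by the map $\ell$ of proposition~\ref{periods}. We obtain a Hermitian form $Q$ on $\Lambda^k\fg^*$ such that
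\begin{equation}\label{Q}
I(p,e)=Q(\ev_x^*e,\ev_x^*e),\qquad x=\pi(p),
\end{equation}
for all $p$ close to $p_0$ and all $e$.

Now let $p_0$ vary. The pairs $(p,e)$ with $p\in R^\circ\cap\pi^{-1}(U)$ form the total space of a holomorphic line bundle, on which $\ev_x^*e\in\Lambda^k\fg^*$ is a holomorphic function. By~\eqref{Q}, the function $I$ is real analytic on this space. By analytic continuation, \eqref{Q} holds with a single form $Q$ over each connected component of $R^\circ\cap\pi^{-1}(U)$.

There are at most $m$ such components. Indeed, $U\cap M_1$ is connected, the covering $M'\to M_1$ has degree at most $m$, the group $D^s$ is connected, and $R\setminus R^\circ$ is a nowhere dense analytic set. Consequently, over any relatively compact subset of $U$, including near the points of $M\setminus M_1$, we have $I(p,e)\le C|\ev_x^*e|^2$ for some constant $C$. Finitely many such subsets cover $M$, and~\eqref{norm} concludes the proof.
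\end{proof}

\begin{proof}[Proof of theorem~\ref{bound}]
The set $\pi(R^\circ)$ is dense in $M$. Let $p\in R^\circ$, let $\cO$ be the orbit of $\pi(p)$, and choose $e\neq0$. Write $P$, $\nu$ and $I$ for $P_p$, $\nu_{p,e}$ and $I(p,e)$.

At a point $q\in P$ over $y\in\cO$ we have $\nu=\pi^*e_q$ for a nonzero $e_q\in\Lambda^kT_y^*\cO$. By uniqueness, $\nu=\nu_{q,e_q}$. Proposition~\ref{hermitian}, applied at $q$, gives
$$I\le C\,J(y)^2|e_q|^2 .$$
The fiber $P_y$ of $P\to\cO$ over $y$ is nonempty and has dimension $d$. Each of its components is a component of a level set of $\Phi$ in a fiber of $R\to M'$, where $\Phi$ is algebraic. By lemma~\ref{compactify}(ii), $\kappa^d$ is positive on $P_y$ and $\int_{P_y}\kappa^d\ge1$. Integration along the fibers shows that $I>0$ and that
$$I=\int_{\cO}\Big(\int_{P_y}|e_q|^2\,\kappa^d\Big)\,dA(y)\ \ge\ \frac IC\int_{\cO}J^{-2}\,dA .$$
It remains to divide by $I$.
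\end{proof}

\section{Orbits of the local Killing algebra}\label{s4}

We give each orbit the \emph{quotient metric}
$$\|v\|=\min\{|\xi| : \xi\in\cG_x,\ \xi(x)=v\},\qquad v\in T_x\cO .$$
On a $k$-dimensional orbit its volume measure is $J^{-2}dA$. So theorem~\ref{bound} says that the generic orbits have uniformly bounded volume for this metric. We now show that they cannot collapse.

For small $\xi\in\cG_x$, let $E_x(\xi)$ be the image of $x$ under the time one flow of $\xi$. Let $\fm_x$ be the orthogonal complement of $\ker\ev_x$ in $\cG_x$. The injectivity in the next lemma rests on the absence of short periodic orbits~\cite{Yo}, which is used in the same way for singular foliations in~\cite{De}.

\begin{lemma}\label{local}
There is $\varepsilon>0$ such that the following holds for every $x\in M$.

(i) For $|\xi|\le\varepsilon$, the point $E_x(\xi)$ is defined, depends continuously on $(x,\xi)$, and satisfies $J(E_x(\xi))\le2J(x)$.

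(ii) On the ball of radius $\varepsilon$ in $\fm_x$, the map $E_x$ is injective. Its differential multiplies lengths by a factor between $1/2$ and $2$, the orbit being endowed with the quotient metric.
\end{lemma}

\begin{proof}
By compactness, it is enough to treat the points $x$ of a relatively compact subset of a coordinate ball $U$. The flows of small elements of $\fg=\cG(U)$ define a local action of a Lie group. All the estimates below are uniform in $x$.

Put $g=\exp\xi$ and $y=gx$. We have $\ev_y=dg\circ\ev_x\circ\Ad(g)^{-1}$. Both $dg:T_xM\to T_yM$ and $\Ad(g):\cG_x\to\cG_y$ multiply norms by $1+O(|\xi|)$. This proves (i), and shows that $dg$ multiplies the quotient norm by $1+O(|\xi|)$.

The derivative of $E_x$ at $\xi$ in the direction $\eta$ is $dg(\ev_x\eta')$, with $\eta'=\eta+O(|\xi||\eta|)$. For $\eta\in\fm_x$, its quotient norm is thus $|\eta|(1+O(|\xi|))$. This gives the bound on the differential.

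Suppose that $E_x(\xi)=E_x(\xi')$, with $\xi,\xi'$ in the $\varepsilon$-ball of $\fm_x$. Write $\exp\zeta=\exp(-\xi')\exp\xi$. Then $E_x(\zeta)=x$ and
\begin{equation}\label{bch}
|\zeta-(\xi-\xi')|=O(\varepsilon)\,|\xi-\xi'| .
\end{equation}
In coordinates, the vector field $\zeta$ has Lipschitz constant $L=O(\varepsilon)$. Its trajectory $\gamma$ starting at $x$ therefore satisfies
$$|\dot\gamma(t)-\zeta(x)|\le(e^L-1)\,|\zeta(x)|,\qquad 0\le t\le1 .$$
Since $\gamma(1)=\gamma(0)$, integration gives $|\zeta(x)|\le(e^L-1)|\zeta(x)|$. For $\varepsilon$ small this forces $\zeta(x)=0$. Then $\zeta$ is orthogonal to $\xi-\xi'\in\fm_x$, and~\eqref{bch} gives $\xi=\xi'$.
\end{proof}

By (ii), the image under $E_x$ of the $\varepsilon$-ball of $\fm_x$ contains the open ball of radius $\varepsilon/2$ around $x$ for the quotient metric, and lies in the ball of radius $2\varepsilon$. Two consequences follow. First, balls of radius $\varepsilon/4$ are relatively compact in the orbit, so every orbit is complete. Second, in a $k$-dimensional orbit every ball of radius $2\varepsilon$ has volume at least some constant $v_0>0$.

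Let $\mathcal R_j\subset M\times M$ be the set of pairs $(x,y)$ such that $y$ is obtained from $x$ by $j$ moves $z\mapsto E_z(\xi)$ with $|\xi|\le\varepsilon$. This set is compact, by (i). Call an orbit \emph{generic} if it has dimension $k$ and satisfies the estimate of theorem~\ref{bound}.

\begin{proposition}\label{diameter}
Generic orbits are compact, and there is an integer $j$ such that $\cO\times\cO\subset\mathcal R_j$ for every generic orbit $\cO$.
\end{proposition}

\begin{proof}
A minimizing geodesic of length $4\varepsilon l$ in $\cO$ carries the centers of $l+1$ disjoint open balls of radius $2\varepsilon$. Hence $(l+1)v_0\le C$, and the diameters of the generic orbits are uniformly bounded. Being complete, these orbits are compact. Two points of $\cO$ are joined by a geodesic of bounded length, which we cut into pieces of length at most $\varepsilon/4$. Each piece is covered by one move.
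\end{proof}

\begin{proposition}\label{rank}
The function $J$ does not vanish. In other words, all the orbits have dimension $k$.
\end{proposition}

\begin{proof}
Let $\cO$ be a generic orbit and $x\in\cO$. By proposition~\ref{diameter} and lemma~\ref{local}(i), we have $J\le2^jJ(x)$ on $\cO$. Hence
$$\int_{\cO}dA\le4^jJ(x)^2\int_{\cO}J^{-2}\,dA\le4^jC\,J(x)^2 .$$
On the other hand, $\cO$ is a compact complex submanifold of $M$. Apply Lelong's inequality~\cite{Le} in a coordinate ball of fixed radius centered at a point of $\cO$. It bounds $\int_{\cO}dA$ from below by a positive constant independent of $\cO$. So $J$ is bounded from below by a positive constant on a dense subset of $M$, and by continuity on $M$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{general}]
By proposition~\ref{rank}, the orbits are the leaves of a nonsingular holomorphic foliation.

Let $x$ and $y$ lie in the same orbit. Then $y=g(x)$, where $g$ is a composition of flows of Killing fields, defined on a neighborhood of $x$. If $x'$ is close to $x$ and has a generic orbit, then $(x',g(x'))\in\mathcal R_j$. Letting $x'$ tend to $x$, we get $(x,y)\in\mathcal R_j$. So the orbit equivalence relation is the compact set $\mathcal R_j$.

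Every orbit therefore has finite diameter for its complete quotient metric, and is compact. Since the equivalence relation is closed, the leaf space is Hausdorff. By Epstein's theorem~\cite{Ep}, a foliation with compact leaves and Hausdorff leaf space has finite holonomy groups. Hence the foliation is a holomorphic Seifert fibration.
\end{proof}

\section{Local homogeneity and algebraic reduction}\label{s5}

\begin{proof}[Proof of theorem~\ref{main}]
Apply theorem~\ref{general} with $\psi$ constant. If one orbit is open, then all of them are, and there is only one because $M$ is connected.
\end{proof}

\begin{proof}[Proof of theorem~\ref{gromov}]
Choose $m$ such that $H^0(M,K_M^m)$ is a line, spanned by $\Omega$. Let $\psi$ be the meromorphic connection on $K_M^m$ for which $\Omega$ is parallel. It is a meromorphic geometric structure of order two, given by $-df/f$ in a chart where $\Omega=f\,(dz_1\wedge\dots\wedge dz_n)^m$. A local biholomorphism preserves $\psi$ if and only if it multiplies $\Omega$ by a constant.

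Every automorphism of $M$ preserves the line $\CC\Omega$, and hence $\psi$. So the automorphism group of $(\phi,\psi)$ has a dense orbit. By theorem~\ref{opendense}, the sheaf of Killing fields of $(\phi,\psi)$ has an open orbit. It preserves $\Omega$ up to constants, so by theorem~\ref{general} it is transitive on $M$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{reduction}]
Let $\Omega$ be a nonzero section of some $K_M^m$. Let $u_1,\dots,u_l$ generate the field of meromorphic functions of $M$, which is finitely generated~\cite{Ue}. Apply theorem~\ref{general} to $\psi=(\Omega,u_1,\dots,u_l)$. We obtain a holomorphic Seifert fibration $M\to B$ whose fibers are the orbits of $\cG$.

Every meromorphic function on $M$ is constant on the general fiber. As the fibers are connected, it descends to a meromorphic function on the normal space $B$. Hence $M$ and $B$ have the same function field, and $\dim B\ge a(M)$. Theorem~\ref{opendense} gives $\dim B\le a(M)$. So $B$ is a Moishezon orbifold and $M\to B$ is an algebraic reduction of $M$.

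Let $F$ be a fiber. A saturated neighborhood of $F$ has a finite unramified cover $X$ which is a smooth proper family with connected fibers over a ball. Its central fiber $\widetilde F$ covers $F$. The zero set of $\Omega$ is a union of orbits, so the divisor of $\Omega$ on $X$ is the pull-back of the divisor of a holomorphic function $f$ on the ball. Then $\Omega/f$ trivializes $K_X^m$. Since $\widetilde F$ has trivial normal bundle, $K_{\widetilde F}^m$ is trivial. Taking the norm along $\widetilde F\to F$ shows that $K_F$ is torsion.
\end{proof}

The fibration obtained in this way controls every other structure on $M$, rigid or not.

\begin{corollary}\label{all}
Let $M$ and $\phi$ be as in theorem~\ref{reduction}, and let $\chi$ be any meromorphic geometric structure on $M$. Then each fiber of the algebraic reduction lies in an orbit of the Killing fields of $(\phi,\chi)$, and the polar set of $\chi$ is a union of fibers.

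In particular, if $a(M)=0$, then $K_M$ is torsion and every meromorphic geometric structure on $M$ is holomorphic and locally homogeneous.
\end{corollary}

\begin{proof}
Repeat the previous proof with $\chi$ added to $\psi$. The old and the new foliations are nonsingular, and on a dense open set both are tangent to $\bigcap_i\ker du_i$. So they coincide. The polar set of $\chi$ is a union of orbits of the new sheaf.
\end{proof}

We end with three remarks on the hypotheses.

\begin{remark}
The pluricanonical form is needed. Consider the Hopf surface obtained as the quotient of $\CC^2\setminus\{0\}$ by $(z_1,z_2)\mapsto(2z_1,3z_2)$. It has no nonconstant meromorphic function and no nonzero pluricanonical form. Let $\phi$ consist of the flat affine connection and the two vector fields $z_1\partial/\partial z_1$ and $z_2\partial/\partial z_2$. Its Killing algebra is spanned by these two fields. The automorphism group has an open dense orbit, whose complement consists of two elliptic curves on which $\phi$ is not locally homogeneous. So the conclusions of theorems~\ref{reduction}, \ref{main} and~\ref{gromov} all fail.
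\end{remark}

\begin{remark}
Rigidity is needed at every point. Blow up a point in a torus of dimension at least two and algebraic dimension zero. The result has Kodaira dimension zero, and its flat connection is holomorphic and rigid away from the exceptional divisor. Its canonical bundle is not torsion. By corollary~\ref{all}, it carries no holomorphic rigid geometric structure at all.
\end{remark}

\begin{remark}
The complex structure is used in lemma~\ref{type} and in Lelong's inequality, neither of which has a real counterpart. The first assertion of theorem~\ref{main} is indeed false for real structures. On an ellipsoid of revolution which is not a sphere, the orbits of the Killing algebra are circles shrinking to two fixed points.
\end{remark}

\end{document}
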